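\documentclass{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\cO{\mathcal{O}}
\def\cK{\mathcal{K}}
\def\bG{\mathbf{G}}
\def\ff{\mathfrak{f}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fp{\mathfrak{p}}
\def\ad{\mathrm{ad}}
\def\disc{\operatorname{disc}}
\def\meas{\operatorname{meas}}
\def\rank{\operatorname{rank}}
\def\eps{\varepsilon}
\def\qed{\hfill$\Box$\medskip}

\begin{document}
\title{Units, Involutions and Congruence Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
Let $G$ be an absolutely almost simple simply connected group over a number field. We prove Serre's conjecture that its congruence kernel is finite in higher rank. The open cases were anisotropic groups of types $A_r$, $D_4$ and $E_6$. The proof uses the Margulis--Platonov conjecture, which is established in a recent preprint, and needs no Riemann hypothesis. If the kernel is not central, a random element of the profinite completion has a very small centralizer. We show that, on the contrary, a positive proportion of the elements of the lattice commute with a unit which is visible modulo a small prime. This is done by counting pairs of involutions, and depends on an extremal problem for filtrations of a Lie algebra. The known estimates for the subgroup growth and the number of higher rank lattices are thereby freed from Serre's conjecture.

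\section*{Statement of results: arithmetic groups}

Let $K$ be a number field, $G$ an absolutely almost simple simply connected $K$-group, and $S$ a finite set of places containing the archimedean ones. Assume that $G_S=\prod_{v\in S}G(K_v)$ is not compact. One can complete $G(K)$ with respect to all $S$-arithmetic subgroups, or with respect to the congruence subgroups only. This gives an exact sequence
\[1\to C\to\widehat G\to G(\A^S)\to1,\]
where $\A^S$ denotes the adeles away from $S$. When the \emph{congruence kernel} $C$ is finite, counting subgroups of an arithmetic group is essentially the same as counting congruence subgroups. Serre \cite{Se} conjectured that this happens if $\rank_SG=\sum_{v\in S}\rank_{K_v}G\ge2$ and $G$ is isotropic at every finite place of $S$.

For $K$-isotropic groups the conjecture is a theorem of Raghunathan, following Bass, Milnor, Serre and Matsumoto (see \cite{Ra,PR2}). Kneser, Rapinchuk and Tomanov proved it for anisotropic groups of all types other than $A_r$, $D_4$ and $E_6$ \cite[Theorems 9.23, 9.24]{PlR}. In those three types it has remained open, even for the norm one group of a quaternion algebra \cite{Rap}.

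Let (MP) denote the Margulis--Platonov conjecture: every non-central normal subgroup of $G(K)$ is the preimage of an open normal subgroup of $\prod G(K_v)$, the product being over the finite places where $G$ is anisotropic. For inner forms of type $A$ it was completed by Segev and Seitz (see \cite{Seg}). A proof for all $G$ is given in the preprint \cite{O}.

\begin{theorem}\label{main}
Let $\rank_SG\ge2$ and let $G$ be isotropic at every finite place of $S$. Granting (MP) for $G$, the congruence kernel is central and finite.
\end{theorem}

The kernel is then dual to the metaplectic kernel, which is computed in \cite{PR1}. Let $E/K$ be the smallest Galois extension over which $G$ is of inner type. We use two general facts about $C$. In the new cases (MP) enters only through them.

(F1) The group $C/\overline{[\widehat G,C]}$ is finite \cite[\S2]{PR2}.

(F2) Let $S_1\supset S$ contain no finite place where $G$ is anisotropic. Suppose it contains almost all places which split completely in some finite Galois extension of $K$ containing $E$. Then the congruence kernel for $S_1$ is trivial \cite[Theorem B]{PR2}, \cite[Theorem 1.1]{Rap}.

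\subsection*{Lattices}

By Margulis' arithmeticity theorem, Theorem \ref{main} applies to every irreducible lattice of higher rank. Let $s_n(\Gamma)$ be the number of subgroups of index at most $n$ in $\Gamma$. Let $L_H(x)$ be the number of conjugacy classes of lattices of covolume at most $x$ in $H$. Combining Theorem \ref{main} and \cite{O} with \cite[Theorem 2]{GLNP} and \cite[Theorem 1]{BL} gives:

\begin{theorem}
(i) If $H$ is a simple Lie group of real rank at least $2$, there are $a,b>0$ such that $x^{a\log x}\le L_H(x)\le x^{b\log x}$ for all large $x$.

(ii) Let $\Gamma$ be an irreducible lattice in a characteristic $0$ semisimple group of rank at least $2$ without compact factors, with Coxeter number $h$. Assuming GRH,
\[\lim_{n\to\infty}\frac{\log s_n(\Gamma)}{(\log n)^2/\log\log n}=\frac{(\sqrt{h(h+2)}-h)^2}{4h^2}.\]
\end{theorem}

Both statements previously assumed Serre's conjecture. We do not remove GRH from (ii), where it is used to count primes.

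The study of $C$ through centralizers and tori goes back to Serre, and was developed by Prasad and Rapinchuk \cite{PR2}. Our new input comes from arithmetic statistics. We use Bhargava's averaging method, with orbit problems modelled on those of Bhargava--Gross \cite{BG}, Thorne \cite{Th} and Laga \cite{La} for Lie algebras. The closest precedent is the count by Shankar, Siad and Swaminathan \cite{SSS}, which corresponds to split type $A_2$ over $\mathbb Q$. Using the cusp to control square factors of a discriminant is an idea of Bhargava, Shankar and Wang \cite{BSW}.

\section*{Proofs: two estimates}

We may assume that $G$ is anisotropic of type $A_r$, $D_4$ or $E_6$. Write $r$ for its absolute rank, $Z$ for its centre, $W$ for its Weyl group, $\omega_i$ for its fundamental weights and $\rho=\sum\omega_i$. The involution $-w_0$ is denoted by $*$, the dominant conjugate of a vector $c$ by $c^+$, and $|\F_v|$ by $q_v$.

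Fix a large finite set $S'\supsetneq S$, containing all places of bad reduction and all divisors of $|W|$, such that the ring $\cO$ of $S'$-integers is principal. For $v\in S'$ choose a maximal $K_v$-torus $T_v$. It should contain a maximal split torus if $v\in S$, and be anisotropic otherwise. For $v\in S'\setminus S$ choose a compact open $U_v^+\subset G_{\ad}(K_v)$ containing $T_{v,\ad}(K_v)$. Choose also a torsion-free compact open $U_v\subset G(K_v)$ whose image is a normal subgroup of $U_v^+$. Outside $S'$ take integral points. These define arithmetic groups $\Gamma\subset G(K)$ and $\Gamma^+\subset G_{\ad}(K)$, with $\Gamma$ normal of finite index in $\Gamma^+$.

A \emph{test set} $\Psi$ is a single root if $r=1$, and a pair of roots at an angle of $60^\circ$ if $r\ge2$. Let $k$ be a multiple of $4|Z|$ and let $v$ split completely in $E(\mu_{k^3})$. A regular element $x$ of a split maximal torus of $G(\F_v)$ is \emph{good} for $\Psi$ if its image in the adjoint torus
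\begin{itemize}
\item is a $k$-th power and has order divisible by $k$, and
\item has the same order as $(\alpha(x))_{\alpha\in\Psi}$.
\end{itemize}
For large $v$, a proportion $\gg k^{-r-1}$ of the semisimple classes are good. To see this take $x=x_0^k$. If $r\ge2$, ask that $(\alpha(x_0))_{\alpha\in\Psi}$ have order $q_v-1$, which has probability $\gg\prod_\ell(1-\ell^{-2})$. If $r=1$, ask that $x_0$ not be an $\ell$-th power for any prime $\ell\mid k$.

Let $\Sigma_v$ be the set of $x\in\widehat\Gamma$ with the following property: for some $\Psi$ the reduction of $x$ modulo $v$ is good, and $x$ commutes with some $y\in\widehat{\Gamma^+}$ such that $\alpha(y)$ is not a fourth power in $\F_v$ for some $\alpha\in\Psi$. This set is closed. We estimate its Haar measure in two ways.

\begin{theorem}\label{upper}
Suppose that $C$ is not central. There is a $k_0$ such that, for each multiple $k$ of $k_0$, infinitely many $v$ split completely in $E(\mu_{k^3})$ and satisfy $\meas\Sigma_v\ll k^r2^{-k/12}$.
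\end{theorem}

\begin{theorem}\label{lower}
There is a $\delta>0$ with the following property. Let $k$ be large, and let $V$ consist of $k^{r+2}$ sufficiently large places which split completely in $E(\mu_{k^3})$. Then $\meas\bigcup_{v\in V}\Sigma_v\ge\delta$.
\end{theorem}

For large $k$ these are incompatible. So $C$ is central, and it is finite by (F1). This proves Theorem \ref{main}. Below, implied constants do not depend on $k$ or $V$ unless indicated.

\subsection*{The upper bound}

Put $C_1=\overline{[\widehat G,C]}\ne1$ and $A=C/C_1$. Choose a continuous epimorphism $\varphi$ from $C_1$ to a finite simple group $F$. It extends to an open subgroup $\cK_0\subset\widehat\Gamma$ with $\cK_0\cap C=C_1$. We may take the image of $\cK_0$ in $G(\A^S)$ to be a product $\prod U_u'$, with $U'_u$ normalized by $U_u^+$.

Let $\cK_1$ be topologically generated by $C_1$ and the $|A|$-th powers in $\cK_0C$. It is open and normal in $\widehat{\Gamma^+}$. Call the quotient $\Lambda$, and take $k_0$ large and divisible by $4|Z||A||\Lambda|$.

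For large $v$ split in $E(\mu_{k^3})$, let $\cK_v$ be the kernel of $\cK_1\to G_{\ad}(\F_v)$. Then
\[G(\F_v)/Z\ \subset\ Q_v:=\widehat{\Gamma^+}/\cK_v\ \subset\ G_{\ad}(\F_v)\times\Lambda .\]
Let $D_v$ be the largest quotient of $\cK_v$ which is a power of $F$. If $F$ is abelian put $M_v=\mathrm{Hom}(D_v,F)$. Otherwise let $M_v$ be the complex permutation module on the simple factors of $D_v$. Call $v$ \emph{active} if $G(\F_v)/Z$ acts non-trivially on $M_v$.

\medskip
\textbf{Active places satisfy the bound.} Fix commuting elements $\bar x,\bar y\in Q_v$ which are images of $x,y$ as in the definition of $\Sigma_v$. Let $j\ge k$ be the index of $\langle x\rangle$ in $(\F_v^\times)^\Psi$.

Extend scalars and decompose $M_v$ under the product of the root groups in $\Psi$. This abelian group acts non-trivially, because $G(\F_v)/Z$ is simple. Its characters which are non-trivial on each factor form a torsor under $(\F_v^\times)^\Psi$. If $r\ge2$ all of them occur, since a Levi subgroup is transitive on the non-trivial characters. If $r=1$ at least half occur.

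The group $\langle\bar x\rangle$ acts freely on these characters, because $|\Lambda|$ divides the order of the image of $x$. The element $\bar y$ moves every orbit. Hence $\bar y-1$ has rank at least $j/4$ on the $\bar x$-invariants of $M_v$.

Now work modulo $\ker(\cK_v\to D_v)$. Given $\bar x$, the element $x$ is uniformly distributed in a coset of $D_v$. We claim that it commutes with a lift of $\bar y$ with probability at most $2^{-j/12}$. If $F$ is abelian, this is an affine condition of codimension at least $j/4$ on the $\bar x$-coinvariants of $D_v$.

If $F$ is not abelian, $\bar y$ moves at least $j/4$ of the $\bar x$-orbits of simple factors. So there are at least $j/12$ disjoint pairs of orbits $(o,\bar yo)$. The first return of $x$ on an orbit is a uniform element of a coset of $F$ in $\mathrm{Aut}\,F$, and different orbits give independent elements. Commutation forces the $F$-conjugacy class at $\bar yo$ to be determined by that at $o$. Each class fills at most half of its coset, since every automorphism of $F$ has a non-trivial fixed point \cite{Ro}. The claim follows.

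Modulo $\langle\bar x\rangle$ there are at most $|\Lambda|j^r$ choices of $\bar y$. Therefore $\meas\Sigma_v\ll k^r2^{-k/12}$.

\medskip
\textbf{There are infinitely many active places.} Put $\widetilde G=\widehat G/C_1$. Let $\widetilde G_v$ be the commutator subgroup of the preimage of $G(K_v)$ in $\widetilde G$. It is perfect and normal. For large $v$ it contains the lift $\widetilde U_v\subset\cK_1/C_1$ of $U_v=G(\cO_v)$.

Suppose also that $v$ splits completely in a fixed field which trivializes the finite group $H^1(\cO,Z^\vee)$. Then there is a $d\in G_{\ad}(K)$ which lies in $U_u^+$ for all $u\notin S\cup\{v\}$, and in a minuscule double coset at $v$. Indeed, Poitou--Tate duality gives a class in $H^1(K,Z)$ which is trivial on $S'$, has the required ramification at $v$, and is unramified elsewhere. It comes from $G_{\ad}(K)$ by the Hasse principle, and strong approximation adjusts the representative.

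The group $U_v\cap dU_vd^{-1}$ contains a split maximal torus over $\cO_v$ and the first congruence subgroup. Let $Y$ be the preimage in $\widehat G$ of its product with $\prod_{u\ne v}U'_u$. Then $\cK_v$ lies in the closed group generated by $C_1$ and the $|A|$-th powers in $Y$; here we use $q_v\equiv1$ modulo $|Z||A|$. Hence $\cK_v\subset d\cK_0d^{-1}$, and $\varphi'=\varphi\circ\mathrm{Ad}(d^{-1})$ is defined on $\cK_v$.

If $v$ is large and inactive, then $\widetilde U_v$ fixes $\varphi'|_{C_1}$ up to inner automorphisms of $F$. So does $d\widetilde U_vd^{-1}$. These two groups generate $\widetilde G_v$, because $U_v$ is a maximal subgroup of $G(K_v)$. By normality, $\widetilde G_v$ fixes every $\widehat G$-conjugate of $\varphi$ in the same sense.

Let $R$ be the intersection of the kernels of these conjugates. Put $\mathcal G=\widehat G/R$ and $D=C_1/R\ne1$. We have shown that the preimage of $\widetilde G_v$ acts on $D$ by inner automorphisms. Let $N_v$ be the commutator subgroup of the centralizer of $D$ in that preimage. It is perfect, normal in $\mathcal G$, and maps onto $G(K_v)$. It acts trivially on $D$ and on $A$, hence on $C/R$.

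Suppose that almost all the places under consideration are inactive. Let $\mathcal S$ be the set of the large inactive ones, and let $N$ be the closed group generated by the $N_v$ with $v\in\mathcal S$. Then $\mathcal G/N$ is a profinite extension of $G(\A^{S\cup\mathcal S})$ in which $G(K)$ is dense. Its kernel is thus a quotient of the congruence kernel for $S\cup\mathcal S$. By (F2), $C/R\subset N$, and so $C/R$ is central in $N$.

If $h\in\mathcal G$ has trivial components in $\mathcal S$, then $u\mapsto[h,u]$ is a homomorphism from $N_v$ to the abelian group $C/R$. It is therefore trivial. Such elements $h$ together with $N$ generate $\mathcal G$, so $C/R$ is central in $\mathcal G$. This contradicts $D\ne1$, and proves Theorem \ref{upper}.\qed

\subsection*{The lower bound}

The proof of Theorem \ref{lower} has four parts:

I. A reduction to a statement about units of tori.

II. An extremal problem for pairs of involutions.

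III. Counting these pairs, which settles the case $r\ge2$.

IV. Genus theory, which settles the case $r=1$.

\medskip
\textbf{Part I:}

The fundamental characters, permuted by $\mathrm{Gal}(E/K)$, send $\gamma\in G$ to its \emph{invariant} $f$ in an affine space $\mathcal A$ over $\cO$. The polynomial $\disc f=\prod_\alpha(1-\alpha)$ is reduced. The centralizers in $G_{\ad}$ of regular elements descend to a smooth commutative group scheme over $\mathcal A$. So $f\in\mathcal A(\cO)$ determines a group scheme $J_f$ over $\cO$. If $\disc f\ne0$, its generic fibre is a torus $T_f$.

Choose $v_0\in S$ where $G$ is isotropic, a non-trivial cocharacter $\lambda_0$ of $T_{v_0}$, and $\varpi\in K_{v_0}$ with $|\varpi|>1$. Put $a=\lambda_0(\varpi)^{4N}$, where $N\to\infty$. Order the roots so that $\lambda_0$ is dominant, and let $X=|\rho(a)|$. For $v\in S'$ fix a small neighbourhood $\mathcal N_v$ in $T_v(K_v)$ of a point at which the roots take distinct values different from $1$. If $v\notin S$, take it inside $U_v$.

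After division by $\omega_i(a)$, the fundamental characters of $az$ tend to characters of the Levi subgroup centralizing $\lambda_0$. These are local coordinates on $\mathcal N_{v_0}$. So the invariants of $a\mathcal N_{v_0}$ contain a box with sides $\asymp|\omega_i(a)|$. Let $\mathcal F$ be the set of $f\in\mathcal A(\cO)$ which lie in this box at $v_0$, and in fixed boxes of invariants of $\mathcal N_v$ at the other $v\in S'$. Then
\[|\mathcal F|\asymp X,\qquad\prod_{v\in S'}|\disc f|_v\asymp X^2.\]
For some $\eps_1>0$, the set $\mathcal F$ is equidistributed, with a power saving, modulo ideals of norm at most $X^{\eps_1}$.

Call $f$ \emph{generic} if the Galois group of $T_f$ over $E$ is $W$, and $f$ lies outside a fixed hypersurface specified in Part II. By Hilbert irreducibility, all but $o(X)$ of the $f\in\mathcal F$ are generic. For these $T_f$ is anisotropic, and by Dirichlet's theorem
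\[\rank J_f(\cO)=\rank_SG\ge2 .\]
This is where the rank hypothesis enters. The condition $v^2\mid\disc f$ has density $O(q_v^{-2})$. So, if $S'$ was chosen large enough, fewer than $1/100$ of the $f$ satisfy it for some $v\notin S'$ with $q_v\le X^{\eps_1}$.

Call a generic $f$ \emph{useful} if there are $v\in V$, a test set $\Psi$ and $\eta\in J_f(\cO)$ such that $f$ modulo $v$ is good for $\Psi$, and $\alpha(\eta)$ is not a fourth power in $\F_v$ for some $\alpha\in\Psi$. If $r=1$ we also require $\disc f$ to be square-free.

\begin{proposition}\label{useful}
For $V$ as in Theorem \ref{lower} and $X$ large, at least $1/20$ of the $f\in\mathcal F$ are useful.
\end{proposition}

\begin{lemma}\label{packet}
There is a compact $\Omega\subset G_S$ with the following property. Discard $1/100$ of the $f\in\mathcal F$, and if $r=1$ also those whose discriminant is not square-free. Then each remaining $f$ is the invariant of $\gg X$ elements of $\Gamma\cap\Omega a\Omega$ whose centralizer in $\Gamma^+$ is $J_f(\cO)$.
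\end{lemma}

\noindent\emph{Proof.} Let $f$ be generic. Choose $x=(x_v)\in G(\A)$ with invariant $f$. Take $x_v$ in the prescribed neighbourhood for $v\in S'$, and integral with regular reduction elsewhere; the latter is possible by the theorems of Lang and Hensel.

The obstruction to conjugating $x$ into $G(K)$ by $G(\A)$ lies in the Galois coinvariants of the coroot lattice \cite[Theorem 6.6]{Ko}. These vanish if $r\ge2$. If $r=1$ they have order $2$, and we remove the obstruction by conjugating $x_v$ by $\mathrm{PGL}_2(\cO_v)$ at a prime dividing $\disc f$. So $x=g^{-1}\gamma_0g$ with $\gamma_0\in G(K)$ and $g\in G(\A)$. Identify $T_f$ with the centralizer of $\gamma_0$.

Put $U^+=\prod_{v\notin S}U_v^+$. For $t$ in a subgroup of bounded index of $T_f(\A)$ we can write $tg=\beta\omega u$, with $\beta\in G_{\ad}(K)$, $u\in U^+$ and $\omega$ in a fixed compact subset of $G_{\ad,S}$. Then $\beta^{-1}\gamma_0\beta$ is an element of the required kind. Normalize the measure on $T_f(\A)$ to be fixed at $S'$ and to give each $J_f(\cO_v)$ mass one. Each of our elements arises from a set of $t$ of bounded measure. So their number is $\gg\mathrm{vol}(T_f(K)\backslash T_f(\A))$.

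The Tamagawa number of $T_f$ is $\asymp1$. An integral invariant volume form on $J_f$ differs from the standard form on the torus by $(\disc f)^{-1/2}$. Thus the volume is
\[\asymp X\,L(1,T_f)\prod_{v\notin S'}\frac{q_v^r}{|J_f(\F_v)|\,L_v(1,T_f)} .\]
The conductor is $X^{O(1)}$. If $r\ge2$ the Artin representation is irreducible of dimension $r$, so its $L$-function has no exceptional zero or pole \cite[Theorem 3]{Sta}. If $r=1$ we discard the $o(X)$ values of $f$ which give the exceptional quadratic field. Then $L(1,T_f)\asymp L(1+1/\log X,T_f)$. For any small fixed $\kappa>0$ the volume is therefore
\[\asymp X\exp\sum_{q_v\le X^\kappa}b_v(f),\qquad b_v(f)=\log\frac{q_v^r}{|J_f(\F_v)|}.\]
The function $b_v$ depends only on $f$ modulo $v$. Its mean and its mean square are $O(q_v^{-2})$, because the trace of the reflection representation has mean zero on each coset of $W$, and $J_f$ has connected fibres outside codimension two. By equidistribution the sum has bounded mean square on $\mathcal F$. Chebyshev's inequality gives the lemma.\qed

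By Proposition \ref{useful} and Lemma \ref{packet}, the closed set $\bigcup_V\Sigma_v$ contains $\gg X^2$ elements of $\Gamma\cap\Omega a\Omega$. Now let $\Gamma'$ be normal of finite index in $\Gamma$. Thickening bounds the number of points of a coset of $\Gamma'$ in $\Omega a\Omega$ by a constant times $X^2$ times a matrix coefficient of $a$ on $L^2(\Gamma'\backslash G_S)$. The action of $G(K_{v_0})$ is ergodic by strong approximation, and hence mixing. So this number is at most
\[(O(1)+o(1))\,X^2/[\Gamma:\Gamma'],\]
with $O(1)$ independent of $\Gamma'$. Thus $\bigcup_V\Sigma_v$ meets a fixed positive proportion of the cosets of every $\Gamma'$. Theorem \ref{lower} is reduced to Proposition \ref{useful}.

\medskip
\textbf{Part II:}

Assume $r\ge2$. Let $\bG$ be the quasi-split inner form of $G$, with a pinning on a Borel pair $(B,T_0)$. Let $\theta_0$ be the involution which exchanges the Chevalley generators of $\alpha_i$ and $-\alpha_i$. Colour the Dynkin diagram alternately, $I=I_1\sqcup I_2$, and put
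\[g_j=\prod_{i\in I_j}\begin{pmatrix}t_i&-1\\1&0\end{pmatrix}_{\alpha_i},\qquad\gamma=g_1g_2,\qquad\theta=g_1\theta_0,\qquad\theta'=g_2^{-1}\theta_0 .\]
The element $\gamma$ is regular in every characteristic, and the $t_i$ are coordinates on $\mathcal A$, triangular in the fundamental characters \cite[\S7]{Ste}. In particular $|t_i|_{v_0}\ll|\omega_i(a)|$ on $\mathcal F$.

Since $\theta_0(g_j)=g_j^{-1}$, both $\theta$ and $\theta'$ are involutions, and $\theta\theta'=\mathrm{Ad}\,\gamma$. Both act on $J_f$ by inversion. We call $(\theta,\theta')$ the \emph{base pair} of $f$, and $(\eta\theta,\eta\theta')$ its \emph{twist} by $\eta\in T_f$. Conjugation by $\xi\in T_f$ multiplies $\eta$ by $\xi^2$. Up to conjugation by $g_2$, exchanging the colours amounts to twisting by $\gamma^{-1}$.

The Galois group preserves the colours except in type ${}^2A_{2m}$, which we call the \emph{unitary case}. There we take for $\bG$ the restriction of scalars of the split group over $E$, and form the base pair over $E$. Let $\iota$ be the composition of $\theta_0$, the diagram automorphism and Galois conjugation. It exchanges $\theta$ and $\theta'$, and $T_f(K)$ consists of the $E$-points inverted by $\iota$. In this case we shall count the pairs $(\eta\theta,\eta\iota)$. Such a pair determines $\eta\theta'$ by conjugation.

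A \emph{filtration} $\ff$ is a real cocharacter $\mu$, taken up to conjugation by its parabolic subgroup $P$. Let $\fg_s$ be the sum of the weight spaces of weight $>s$ in the Lie algebra. Two filtrations have representatives $\mu,\mu'$ in a common torus. Then
\[d(\ff,\ff')=\rho\big((\mu-\mu')^+\big)=\tfrac14\sum_\alpha|\alpha(\mu)-\alpha(\mu')|\]
is a metric on the building of filtrations. If $\ff$ is invariant under an involution with eigenspaces $\fh$ (for $+1$) and $\fp$ (for $-1$), put
\[\chi(\ff)=\tfrac12\int_0^\infty(\dim\fp_s-\dim\fh_s)\,ds .\]
If $\mu$ lies in the fixed group $H$ and is dominant, then $\chi=\rho(\mu)-2\rho_H(\mu)$.

Let $c=\sum c_i\alpha_i^\vee\ne0$ be dominant, so that all $c_i>0$. The \emph{standard pair} of filtrations with these coefficients is
\[\mu=\sum_{i\in I_1}c_i\alpha_i^\vee,\qquad\mu'=-\sum_{i\in I_2}c_i\alpha_i^\vee .\]
The first is invariant under the base involution $\theta$, and the second under $\theta'$. Conjugating by an element of $P$ makes $\theta$ act on $T_0$ as $-\prod_{I_1}s_i$, and the only roots it then fixes are the $\pm\alpha_i$ with $i\in I_1$. Hence $\chi(\mu)=\sum_{I_1}c_i$, and likewise $\chi(\mu')=\sum_{I_2}c_i$. So $d=\chi+\chi'$ for a standard pair. Since the diagram is connected and $r\ge2$, we also have
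\begin{equation}\label{sign}
\alpha_i(\mu)\,\alpha_i(\mu')>0\quad\text{for every simple root }\alpha_i .
\end{equation}

\begin{theorem}\label{extremal}
Let $f$ be generic and $\eta\in T_f(K)$. Let $\ff,\ff'$ be $K$-rational filtrations invariant under $\eta\theta$ and $\eta\theta'$ respectively. Then
\[d(\ff,\ff')\ge\chi(\ff)+\chi(\ff').\]
Suppose that equality holds and $(\ff,\ff')\ne0$. Then, after possibly exchanging the colours and replacing $\eta$ by $\eta\gamma$, we have $\eta=\xi^2$ with $\xi\in T_f(K)$, and $\xi^{-1}$ carries $(\ff,\ff')$ to a standard pair.
\end{theorem}

In the unitary case the theorem is read over $E$.

\medskip
\noindent\emph{Proof.} Primes refer to the second involution. We include the equations $\alpha(\gamma)=\pm1$ in the excluded hypersurface. Then $\fh\cap\fp'=\fp\cap\fh'=0$, and $\fp\cap\fp'$ is a Cartan subalgebra. For $s\ge0$ the space $\fp_s\cap\fp'_s$ consists of nilpotent elements, so it is zero. Therefore
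\begin{align*}
2d&=\int_0^\infty\big(2\dim(\fg_s+\fg'_s)-\dim\fg_s-\dim\fg'_s\big)\,ds\\
&\ge\int_0^\infty\big(2\dim\fp_s+2\dim\fp'_s-\dim\fg_s-\dim\fg'_s\big)\,ds=2\chi+2\chi'.
\end{align*}
Equality means that
\begin{equation}\label{tight}
\fg_s+\fg'_s=\fp_s\oplus\fp'_s\qquad(s\ge0).
\end{equation}
Assume this from now on.

\emph{Step 1: the relative position is that of a standard pair.} Over $\bar K$ choose Borel subgroups of $P$ and $P'$ stable under the respective involutions. The filtrations have dominant $*$-invariant types $\mu,\mu'$, and $d=\rho((\mu-w\mu')^+)$ for any $w$ in a double coset $W_\mu wW_{\mu'}$. The longest such $w$ involves a simple reflection from each $*$-orbit. Otherwise $P$ and $P'$ would lie in a proper $K$-parabolic subgroup stable under both involutions, and $T_f$ would be isotropic.

Going up in the Bruhat order does not decrease $\rho((\mu-w\mu')^+)$. Indeed, put $x=\alpha(\mu)\ge0$ and $y=\alpha(w\mu')\ge0$. Replacing $w$ by $s_\alpha w$ adds $y\alpha^\vee$ to $\mu-w\mu'$, and the value of $\alpha$ on the result is $x+y$. The increase is strict unless $xy=0$, and then the double coset is unchanged.

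So it suffices to treat those $w$ which contain exactly one reflection from each $*$-orbit. For these we must show that $\rho(c^+)\ge\chi+\chi'$, where $c=\mu-w\mu'$, and that equality forces $(\mu,w\mu')$ to be standard for some base and colouring. We may exchange the two filtrations, which inverts $w$.

\emph{Type $A_{n-1}$.} Put $m=\lfloor n/2\rfloor$ and $\sigma(i)=n+1-i$. Here $\chi(\mu)=\mu_1+\dots+\mu_m$. If $n$ is even, $w$ contains only one neighbour of $s_m$, so we may assume that it begins with $s_m$. Remove this letter and put $\tilde\mu=s_m\mu$. If $n$ is odd put $\tilde\mu=\mu$. Let $\pi$ be the inverse of the remaining permutation. Conjugating by $\sigma$ if necessary, we may assume that $\pi$ preserves $\{1,\dots,m\}$. Up to order, the entries of $c$ are $u_i=\tilde\mu_i-\mu'_{\pi(i)}$.

Put $\sigma'=\pi^{-1}\sigma\pi$. Then $\sigma\sigma'$ is a product of all the simple reflections other than $s_{n/2}$, each taken once. Hence $i_1=m+1$, $i_2=\sigma'i_1$, $i_3=\sigma i_2,\dots$ lists all the indices, alternately $>m$ and $\le m$. The partial sums $y_j=u_{i_1}+\dots+u_{i_j}$ equal $\tilde\mu_{m+1}+\tilde\mu_{i_j}$ for even $j$, and $\tilde\mu_{m+1}-\mu'_{\pi(i_j)}$ for odd $j$. Therefore
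\[\rho(c^+)\ge\sum_{j<n}y_j=\chi(\mu)+\chi(\mu')+(n-2)\tilde\mu_{m+1},\qquad\tilde\mu_{m+1}\ge0 .\]
If equality holds, then $\tilde\mu_{m+1}=0$ and the $u_{i_j}$ decrease. In this ordering of the basis the pair is standard, with coefficients $y_j$.

\emph{Types $D_4$ and $E_6$.} Use Bourbaki's numbering. The roots fixed by $*$ form a system $D_4$ with central node $\alpha_2$ and outer nodes $\beta_1,\beta_2,\beta_3$. In type $E_6$ the outer nodes are $\alpha_4$, $\alpha_3+\alpha_4+\alpha_5$ and $\alpha_1+\alpha_3+\alpha_4+\alpha_5+\alpha_6$.

Since $\dim\fp-\dim\fh=r$, the involution acts by $-1$ on eight of the twelve positive fixed root spaces. It follows that the $\beta_i$ have a common sign, and that the signs of $(\alpha_2,\beta_i)$ are $(-,-)$, $(+,-)$ or $(-,+)$. These signs determine the involution up to conjugation by the Borel subgroup. Summing the signed roots gives
\[\chi=\chi_0:=\alpha_2+\beta_1+\beta_2+\beta_3\]
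in the first two cases, and $\chi=\chi_0+2\alpha_2$ in the third. In the third case the highest root space lies in $\fh$. If $\alpha_2(\mu)>0$ it is the top step of $\ff$, and (\ref{tight}) puts it inside $\fp'$, which is impossible. So $\chi$ agrees with $\chi_0$ on $\mu$, and likewise on $\mu'$.

The following table lists all $w$, up to inversion and diagram symmetry. In each row $\nu$ is an element of $W\rho$, written in the basis of simple roots. The last two columns give the values of $\nu$ and $-w^{-1}\nu$ on the $*$-invariant fundamental coweights. For $E_6$ these are $\omega_1+\omega_6$, $\omega_2$, $\omega_3+\omega_5$, $\omega_4$. The values of $\chi_0$ are $(1,1,1,1)$ for $D_4$ and $(2,1,4,3)$ for $E_6$.
\[\begin{array}{c|l|l|l|l}
&w&\nu&\text{values of }\nu&\text{of }-w^{-1}\nu\\\hline
D_4&s_2s_1s_3s_4&(1,4,1,1)&(1,4,1,1)&(2,1,2,2)\\
&s_1s_2s_3s_4&(3,1,1,1)&(3,1,1,1)&(2,1,2,2)\\\hline
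E_6&s_2s_1s_3s_4&(5,4,6,3,-2,-3)&(2,4,4,3)&(2,1,4,8)\\
&s_2s_3s_1s_4,\ s_2s_3s_6s_4&(1,4,6,3,-2,1)&(2,4,4,3)&(2,1,4,8)\\
&s_2s_4s_3s_1,\ s_2s_4s_3s_6&(-1,7,2,3,2,3)&(2,7,4,3)&(2,4,4,3)\\
&s_2s_4s_1s_3&(3,7,2,3,2,-1)&(2,7,4,3)&(2,4,4,3)
\end{array}\]
Every row gives $\rho(c^+)\ge\nu(c)\ge\chi_0(\mu)+\chi_0(\mu')$. In the second row equality forces $s_1\in W_\mu\cap W_{\mu'}$. In the last two rows it forces $s_2\in W_\mu\cap W_{\mu'}$. Moving that letter to the other end of $w$ reduces us to the remaining rows.

In those rows equality forces $\mu$ into the span of the three orthogonal roots $\alpha_2+\beta_i+\beta_j$. It forces $\mu'$ into the span of the highest root in type $D_4$, and of the highest root, $\beta_2$ and $\beta_3$ in type $E_6$. Each of these roots pairs to $1$ with $\chi_0$. So the first family, together with the image of the second under $-w$, consists of $r$ roots of $\nu$-height one. They form the base for $\nu$, the vector $c$ is dominant for it, and the pair is standard.

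\emph{Step 2: the involutions.} Move $(\ff,\ff')$ to a standard pair over $\bar K$. We claim that our involutions then lie in the same $P$-orbit and $P'$-orbit as those of the base pair. In type $A$ only one orbit is possible.

In the other types, reflection in a fixed simple root of sign $-$ in the Levi subgroup changes the signs of its neighbours. Thus $(-,-)$ is equivalent to $(+,-)$ if a simple root $\beta_i$ vanishes on the filtration, and to $(-,+)$ if $\alpha_2$ vanishes. The signs $(-,+)$ occur only in the latter case. In the notation of the table, this leaves one orbit on the side of $\mu'$, and at most two on the side of $\mu$. The two have different values of $\dim\fp_0$. But $\dim\fp_0+\dim\fp'_0$ is determined by the filtrations, by (\ref{tight}). The claim follows.

Let $Y$ be the product of the two orbits. It is irreducible, and (\ref{tight}) gives
\[\dim Y=2\dim\fp-\dim\fp_0-\dim\fp_0'=\dim(P\cap P')+r .\]
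Pairs with regular semisimple product have finite stabilizers. So the $(P\cap P')$-conjugates of the $r$-dimensional family of base pairs are dense in $Y$, and the invariants of the remaining pairs lie in a hypersurface. Only finitely many $Y$ occur. We exclude all these hypersurfaces and their translates by $Z$.

Our pair, with its filtrations, is now conjugate to a base pair with standard filtrations. The invariant of that base pair is a translate of $f$ by $Z$. For $z=\prod\alpha_i^\vee(z_i)\in Z$, take $\tau\in T_{0,\ad}$ with $\alpha_i(\tau)=z_i$ on $I_1$ and $\alpha_i(\tau)=z_i^{-1}$ on $I_2$. Conjugation by $\tau$ preserves the family of base pairs and the standard filtrations, and it translates the invariant by $z^{-1}$. So we may take the invariant to be $f$ itself, and the conjugating element to be some $\xi\in T_f(\bar K)$.

\emph{Step 3: rationality.} The Galois conjugates of $\xi$ differ from $\xi$ by elements of the stabilizer $\Theta\subset T_f[2]$ of the filtrations. This subgroup is Galois stable, and hence $W$-stable. Suppose $\Theta\ne1$. Then no root is trivial on $\Theta$, so its connected centralizer is the maximal torus. By complete reducibility, $\Theta$ centralizes a cocharacter of $H$ representing $\ff$. This is impossible, as $H$ meets the torus in a finite group. So $\Theta=1$ and $\xi$ is rational.\qed

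In the unitary case we need a variant. Let $\ff$ be invariant under $\eta\theta$ and let $\ff_0$ be invariant under $\eta\iota$. Put $\ff'=\eta\iota\ff$. Then
\begin{equation}\label{unitary}
d(\ff,\ff_0)=\tfrac12\big(d(\ff,\ff_0)+d(\ff_0,\ff')\big)\ge\tfrac12d(\ff,\ff')\ge\chi(\ff).
\end{equation}
If equality holds and $(\ff,\ff_0)\ne0$, then Theorem \ref{extremal} applies to $(\ff,\ff')$. Its element $\xi$ lies in $T_f(K)$, because $T_f[2]$ has no non-trivial $E$-point.

Moreover, $\ff_0$ then lies in the apartment of the standard pair, at a point $\mu-e$ with $e$ dominant and $e+e^*=\mu-\mu'$. To see this, retract onto the apartment from the dominant chamber. Each of the two vector distances can only decrease in the dominance order, and equality in (\ref{unitary}) shows that neither does. So $\ff_0$ lies in the Weyl cone issuing from $\ff'$. Each $\alpha_i(\mu-e)$ lies between $\alpha_i(\mu)$ and $\alpha_i(\mu')$. Hence (\ref{sign}) holds for $(\ff,\ff_0)$ too.

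\medskip
\textbf{Part III:}

Let $r\ge2$. Call a generic $f\in\mathcal F$ \emph{bad} if it is not useful, and $v^2\nmid\disc f$ for all $v\notin S'$ with $q_v\le X^{\eps_1}$. We shall prove that, for some $\kappa>0$,
\begin{equation}\label{goal}
\#\{\text{bad }f\}\ll X(1-\kappa k^{-r-1})^{|V|}+o(X).
\end{equation}
As $|V|=k^{r+2}$, this gives Proposition \ref{useful}. For each bad $f$ choose
\[\eta\in J_f(\cO),\qquad\eta\notin\langle\gamma\rangle J_f(\cO)^2 .\]
This is possible because the rank is at least $2$.

\emph{Frames.} At $v_0$ put
\[y=\prod_{I_1}\alpha_i^\vee\big(\omega_i(a)^{1/2}\big),\qquad y'=\prod_{I_2}\alpha_i^\vee\big(\omega_i(a)^{-1/2}\big),\]
and put $y=y'=1$ at the other places of $S'$. The formulas for the base pair show that $\theta$ is bounded in the frame $y$, meaning that $y^{-1}\theta y$ is bounded. Likewise $\theta'$ is bounded in the frame $y'$. In the unitary case the second frame used for counting is $(yy')^{1/2}$, in which $\iota$ is bounded. In all cases let $b$ be the quotient of the first frame by the second. Let $\beta$ be its dominant logarithmic absolute value, summed over the places of $E$ in the unitary case. Then $2\rho(\beta)=\log X$.

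In each frame the norm of $\gamma$ on any fixed representation is comparable to its spectral radius. The distinct eigenvalues of $\mathrm{Ad}\,\gamma$ have ratios bounded away from $1$. Applying the first fact to exterior powers, we see that the eigenprojections of $\mathrm{Ad}\,\gamma$ are bounded. So the frames lie within bounded distance of the flat of $T_f$. As an involution inverts this flat, it determines such a frame up to a bounded error.

At each $v\in S'$ write $\eta=\eta_0\xi^2$, where $\eta_0$ has bounded root values. Then the twisted pair is bounded in the frames translated by $\xi$.

\emph{Averaging.} The two members of the twisted pair are integral. By Borel's finiteness theorem they lie in finitely many $\bG(\cO)$-conjugacy classes. Fix representatives, with fixed groups $H,H'\subset\bG$; these are semisimple. The twisted pair is described by a double coset $H(\cO)gH'(\cO)$ with $g\in\bG(\cO)$. After fixing one of finitely many central elements, $f$ is a polynomial function of $g$.

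From now on $\Omega$ denotes various fixed compact subsets of $\bG(\A)$, whose components at $V$ are $\bG(\cO_v)$. Orbit maps are proper. So the frames give $h\in H(\A)$ and $h'\in H'(\A)$, integral outside $S'$, with $h^{-1}gh'\in\Omega b^{-1}\Omega$. We call the triples in a fixed neighbourhood of $(g,h,h')$, and their translates by $H(K)\times H'(K)$, \emph{attached} to $f$. Stabilizers have bounded order. Reduction theory for $H$ and $H'$ therefore gives
\begin{equation}\label{average}
\#\{\text{bad }f\}\ll\iint n(\mu,\mu')\,e^{-2\rho_H(\mu)-2\rho_{H'}(\mu')}\,d\mu\,d\mu' .
\end{equation}
Here $s=e^\mu$ and $s'=e^{\mu'}$ run over the positive chambers of maximal $K$-split tori of $H$ and $H'$. The number $n(\mu,\mu')$ counts the $g$ in attached triples with $h\in s\Omega$ and $h'\in s'\Omega$. These $g$ satisfy $s^{-1}gs'\in\Omega b^{-1}\Omega$. Put $\ell=|\mu|+|\mu'|$.

\emph{The main body.} Let $v\in V$. A point $g\in\bG(\F_v)$ with regular semisimple invariant $f$ is a twist of the base pair by a class $\delta\in T_f(\F_v)/T_f(\F_v)^2$. Call $g$ \emph{forbidden} if $f$ is good for some $\Psi$, and $\alpha(\delta)$ is a non-square for some $\alpha\in\Psi$. Points attached to a bad $f$ are not forbidden.

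The points with a given such invariant form one geometric orbit of $H\times H'$. By Lang's theorem they fall into rational orbits of equal size, which are permuted transitively by twisting with the simply connected torus. As $r\ge2$, every root maps the split simply connected torus onto $\F_v^\times$. So at least half of the points over a good $f$ are forbidden. Forbidden points thus have density $\gg k^{-r-1}$ in $\bG(\F_v)$.

Count the $g$ in each allowed residue class modulo $V$ by thickening. This leads to a matrix coefficient of $b$ between two automorphic functions whose $L^2$-norms are $e^{O(\ell)}$. Strong approximation and property (T) for $\bG(K_{v_0})$ give
\[n(\mu,\mu')\ll X(1-\kappa k^{-r-1})^{|V|}+O_V\big(X^{1-\kappa}e^{O(\ell)}\big).\]
The weight in (\ref{average}) is integrable. So, for a small $\eps_0>0$, the region $\ell\le\eps_0\log X$ satisfies (\ref{goal}). It remains to show that the rest contributes $o(X)$.

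\emph{Bruhat cells.} Subdivide the chambers and conjugate by $\bG(K)$, so that $\mu$ and $\mu'$ are dominant for $B=T_0N$. An \emph{inversion} of $w$ is a root $\alpha>0$ with $w^{-1}\alpha<0$. For a parabolic subgroup $P$, let $\mathsf a_P(x)$ denote the logarithmic Iwasawa component of $x$.

\begin{lemma}\label{cell}
Let $\nu$ be a real Galois invariant weight with $\nu(\alpha^\vee)>1$ for all inversions $\alpha$ of $w$. The number of $g\in B(K)wB(K)$ with $s^{-1}gs'\in\Omega b^{-1}\Omega$ is
\[\ll_{\nu,\eps}X^{1/2+\eps}\exp\big(\nu^+(\beta)+\rho(\mu)+\rho(\mu')-\nu(\mu-w\mu')\big).\]
\end{lemma}

\noindent\emph{Proof.} Put $e_\nu=\exp((\nu+\rho)\circ\mathsf a_B)$. Let $\Phi$ be the indicator function of a spherical thickening of $\Omega b^{-1}\Omega$. Then $e_\nu*\Phi=\widehat\Phi\,e_\nu$. The standard bound for spherical functions gives $\widehat\Phi\ll X^{1/2+\eps}e^{\nu^+(\beta)}$.

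The quotient $B(K)\backslash B(\A)^1$ is compact, and conjugation by $s^{-1}$ keeps compact subsets of $B(\A)^1$ bounded. So for any $x\in\bG(\A)$, the number of $p\in B(K)$ with $s^{-1}px\in\Omega b^{-1}\Omega$ is
\[\ll e^{2\rho(\mu)}\,\widehat\Phi\,e_\nu(s^{-1}x)=e^{(\rho-\nu)(\mu)}\,\widehat\Phi\,e_\nu(x).\]
Sum this over $x=wus'$, with $u\in N_w(K)$ and $N_w=N\cap w^{-1}N^-w$. Since $s'$ is dominant, the sum of $e_\nu(wus')$ is bounded by a constant times the integral over $N_w(\A)$. This intertwining integral converges under our hypothesis \cite[II.1.6]{MW}. It is a constant times $e^{(w^{-1}\nu+\rho)(\mu')}$.\qed

Fix a cell which contains a point with generic invariant. Put
\[c=\mu-w\mu',\qquad\mathrm{def}(\mu,\mu')=\rho(c^+)-\chi(\mu)-\chi'(\mu'),\]
where $\chi=\rho-2\rho_H$ and $\chi'=\rho-2\rho_{H'}$. In the unitary case $\chi'=0$, as $H'$ is a $K$-form of $\mathrm{SL}_{2m+1}$. The function $\mathrm{def}$ is continuous and homogeneous. It is non-negative by Theorem \ref{extremal} and (\ref{unitary}).

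Every inversion has $\alpha(c)\ge0$. So there is a chamber containing $c$ in which all inversions are positive. Apply Lemma \ref{cell} with $1+\eps$ times the $\rho$ of this chamber. Here and below we average $\nu$ over the Galois group, which does not weaken the bound. The contribution of the cell to the integrand of (\ref{average}) is then $\ll X^{1+O(\eps)}e^{-\mathrm{def}}$. So the part of $\ell>\eps_0\log X$ in a closed cone on which $\mathrm{def}>0$ contributes $o(X)$. By compactness, it remains to treat a narrow cone around a point $(\mu_\circ,\mu'_\circ)\ne0$ where $\mathrm{def}$ vanishes.

\emph{The extremal directions.} Apply Theorem \ref{extremal} to the filtrations with the weights $(\mu_\circ,\mu_\circ')$. Let $c_i^\circ>0$ be the coefficients of the resulting standard pair, and use its base. An inversion satisfies $\alpha(\mu_\circ)\ge0\ge\alpha(w\mu'_\circ)$. After applying an element of $W$ which fixes both vectors, we may assume that all inversions are positive. None is simple, by (\ref{sign}). So all have height at least $2$, and Lemma \ref{cell} applies to the dominant weight
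\[\nu=\rho-\kappa\sum c_i^\circ\omega_i\]
for small $\kappa>0$. In a sufficiently narrow cone, the integrand is
\begin{equation}\label{narrow}
\ll X^{1+\eps}\exp\Big(-\kappa\sum c_i^\circ\,\omega_i(\beta-c)+\eps\ell\Big).
\end{equation}
We show that the sum in the exponent is large.

By Theorem \ref{extremal}, any attached point in this cell has $\eta=\xi^2$ with $\xi\in T_f(K)$, after possibly replacing $\eta$ by $\eta\gamma$. By the choice of $\eta$, there is a $v\notin S'$ with $\xi\notin J_f(\cO_v)$. Then $v^2\mid\disc f$. For otherwise, over an unramified extension, the topologically semisimple part of $\gamma$ is centralized by a torus or by $\mathrm{GL}_2$ times a torus; here we use that roots and coroots of the adjoint group are primitive when $r\ge2$. In the second case $\gamma$ generates a maximal quadratic order. In both cases $J_f(\cO_v)$ is the maximal bounded subgroup of $T_f(K_v)$, and so contains $\xi$. As $f$ is bad, we conclude that $q_v>X^{\eps_1}$.

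\begin{lemma}\label{depth}
Let $v\notin S'$, and work over an unramified splitting field. Let $x$ be a point of the building fixed by the base pair, at dominant vector distance $e$ from the origin. For a standard pair $(\mu,\mu')$ with coefficients $c_i$,
\[\langle\mathsf a_P(x),\mu\rangle+\langle\mathsf a_{P'}(x),\mu'\rangle\le-\sum_ic_i\,\alpha_i(e).\]
\end{lemma}

\noindent\emph{Proof.} Write $x=ut\cdot o$, with $u\in N$ and $t$ a translation. For $i\in I_1$, the matrix coefficient of $u^{-1}\gamma u$ from the weight $\omega_i$ to the weight $\omega_i-\alpha_i$ is a unit. For $i\in I_2$ the same holds for the inverse. As $\gamma$ fixes $x$, this gives $|\alpha_i(t)|\le1$ for all $i$. So $\mathsf a_B(x)$ is antidominant, and the same is true at each point of the segment from $o$ to $x$.

Along this segment the derivative of $\mathsf a_B$ lies in $We$, and initially it is $w_0e$. Its pairing with a dominant vector cannot increase, by convexity of Busemann functions. Hence $\mathsf a_B(x)=w_0e$. In the same way $\mathsf a_{B^-}(x)=e$. Also $e^*=e$, because $\theta$ fixes $o$ and $x$.

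Finally, $\langle\mathsf a_P(x),\mu\rangle$ is the minimum of $\langle\mathsf a_{B_1}(x),\mu\rangle$ over the Borel subgroups $B_1\supset T_0$. Take $B_1=B$ for $\mu$, and $B_1=B^-$ for $\mu'$.\qed

Conjugate the attached triple by $\xi^{-1}$. Its involutions become the base pair, and its filtrations become standard. Its frames become $y,y'$ at $S'$, up to a bounded error, and $\xi^{-1}o$ at the other places. Now evaluate the left side of Lemma \ref{depth}, with coefficients $c_i^\circ$, summed over all places.

From the Siegel coordinates, the result is $2\sum c_i^\circ\omega_i(c)+O(\eps\ell+1)$. The places of $S'$ contribute $2\sum c_i^\circ\omega_i(\beta)+O(1)$. By the lemma every other place contributes at most $0$, and the place $v$ found above contributes at most $-\kappa\log q_v$. Hence
\begin{equation}\label{shallow}
\sum c_i^\circ\,\omega_i(\beta-c)\ge\kappa\eps_1\log X-O(\eps\ell+1).
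\end{equation}
In the unitary case this computation is made for $(\ff,\ff')$, with $\beta+\beta^*$ and $c+c^*$ in place of $\beta$ and $c$. The coefficients $c_i^\circ$ are then $*$-invariant, so (\ref{shallow}) follows as well.

For small $\eps$, inequality (\ref{shallow}) gives $\ell\ll\log X$. With (\ref{narrow}), it shows that the narrow cone contributes $O(X^{1-\kappa'})$ for some $\kappa'>0$. This proves (\ref{goal}), and Proposition \ref{useful} for $r\ge2$.

\medskip
\textbf{Part IV:}

Let $r=1$. Then $f$ is a trace $t\in\cO$. Put $\Delta=t^2-4$ and $L=K(\sqrt\Delta)$, so that $T_f(K)=L^\times/K^\times$. We bound R\'edei's conditions by a sieve (compare \cite{FK}). Norms $\mathrm N$ are those of ideals of $\cO$.

We have $\mathrm N(t\pm2)\asymp X$. On average over $\mathcal F$, the primes of norm at most $X^{0.9}$ contribute $(0.9+o(1))\log X$ to $\log\mathrm N(t-2)$. So at least $1/10-o(1)$ of the $t$ are such that $t-2$ has a larger prime factor. Keep only these.

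Fix a small $\eps>0$ and put $z=X^\eps$. Discard those $t$ for which the $z$-smooth part of $\Delta$ has norm greater than $X^{0.1}$. By Markov's inequality this loses a proportion $O(\eps)$. Discard also those for which $\Delta$ is not square-free. This loses less than $1/100+o(1)$, since large square factors of $t\pm2$ are rare. It suffices to show that few of the remaining generic $t$ fail to be useful.

Let $\mathcal U$ be the group of elements of $T_f(K)$ which are bounded at every $v\notin S'$. It has rank at least $2$, it contains the element $\sqrt\Delta$ of order $2$, and $\mathcal U^2\subset J_f(\cO)$. By Hilbert's Theorem 90, the norm embeds $\mathcal U/\mathcal U^2$ in $K^\times/K^{\times2}$. The image has order at least $8$, and consists of classes of divisors of $\Delta$. It contains $2\pm t$, the norms of $1\pm\gamma$.

Take a class in the image outside $\langle2+t,2-t\rangle$, and multiply it by $2\pm t$ if necessary. We obtain a non-square $d=d_1d_2$ in the image, with
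\[d_1\mid t-2,\qquad d_2\mid t+2,\qquad\mathrm Nd_1\ll X^{0.1},\qquad\mathrm Nd_2\ll X^{1/2}.\]
Let $\chi_d$ be its quadratic character. Since $d$ is a norm from $L$, we have $\chi_d(\fp)=1$ at the primes dividing $\Delta/d$, and $-\Delta/d$ is a square modulo the primes dividing $d$.

Suppose $t$ is not useful, and is good at $v\in V$. Then the square of each element of $\mathcal U$ is a fourth power in the cyclic group $T_f(\F_v)$, whose order is divisible by $4$. So each element of $\mathcal U$ is a square there, and $\chi_d(v)=1$.

Fix $d_1,d_2$, and let $d_0$ be the $z$-smooth part of $d$. The divisibility conditions, and the conditions at the primes dividing $d_0$, are congruences modulo $dd_0$. This modulus has norm $\ll X^{0.7}$, and the congruences have density at most $2^{-\omega(d_0)}/\mathrm Nd$. Sieve by the primes of norm at most $z$ with $\chi_d=-1$, and by $V$. The upper bound sieve leaves
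\[\ll\frac{X}{\log X}\cdot\frac{2^{-\omega(d_0)}}{\mathrm Nd}\,\Pi(d)\,\Pi_V(d)\]
values of $t$, where
\[\Pi(d)=\prod_{\mathrm N\fp\le z}\Big(1+\frac{\chi_d(\fp)}{\mathrm N\fp}\Big)\prod_{\fp\mid d}\Big(1+\frac1{\mathrm N\fp}\Big),\qquad\Pi_V(d)=\prod_{v\in V,\ \chi_d(v)=-1}(1-\kappa k^{-2}).\]
There are at most $2^{\omega(d_0)+1/\eps}$ factorizations $d=d_1d_2$.

Let $d$ run over a dyadic range of norms, modulo squares of units. The mean square of $\Pi(d)$ is bounded. This is the usual moment bound for short Euler products: primes up to a small power of $\mathrm Nd$ are handled by equidistribution of $d$, and the larger ones increase the product by at most a bounded factor. As the range grows, the mean square of $\Pi_V(d)$ is at most $(1-\kappa'k^{-2})^{|V|}+o(1)$.

Apply the Cauchy--Schwarz inequality and sum over the $O(\log X)$ dyadic ranges. The number of remaining $t$ which are not useful is
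\[\ll X(1-\kappa'k^{-2})^{|V|/2}+o(X).\]
Since $|V|=k^3$, this is less than $|\mathcal F|/100$ for large $k$. Proposition \ref{useful} follows, and the proof of Theorem \ref{main} is complete.\qed

\begin{thebibliography}{99}
\bibitem{BL} M. Belolipetsky and A. Lubotzky, Manifolds counting and class field towers, \emph{Adv. Math.} 229 (2012), 3123--3146.
\bibitem{BG} M. Bhargava and B. Gross, The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point, in \emph{Automorphic representations and $L$-functions}, Tata Inst. Fund. Res., 2013.
\bibitem{BSW} M. Bhargava, A. Shankar and X. Wang, Squarefree values of polynomial discriminants I, \emph{Invent. Math.} 228 (2022), 1037--1073.
\bibitem{FK} \'E. Fouvry and J. Kl\"uners, On the 4-rank of class groups of quadratic number fields, \emph{Invent. Math.} 167 (2007), 455--513.
\bibitem{GLNP} D. Goldfeld, A. Lubotzky, N. Nikolov and L. Pyber, Counting primes, groups, and manifolds, \emph{Proc. Natl. Acad. Sci. USA} 101 (2004), 13428--13430.
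\bibitem{Ko} R. Kottwitz, Stable trace formula: elliptic singular terms, \emph{Math. Ann.} 275 (1986), 365--399.
\bibitem{La} J. Laga, Graded Lie algebras, compactified Jacobians and arithmetic statistics, \emph{J. Eur. Math. Soc.}
\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem{O} OpenAI, The Margulis--Platonov conjecture over number fields, preprint, September 2026, github.com/openai/math.
\bibitem{PlR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem{PR1} G. Prasad and A. Rapinchuk, Computation of the metaplectic kernel, \emph{Publ. Math. IH\'ES} 84 (1996), 91--187.
\bibitem{PR2} G. Prasad and A. Rapinchuk, On the congruence kernel for simple algebraic groups, \emph{Proc. Steklov Inst. Math.} 292 (2016), 216--246; arXiv:1503.03713.
\bibitem{Ra} M. S. Raghunathan, On the congruence subgroup problem, \emph{Publ. Math. IH\'ES} 46 (1976), 107--161; II, \emph{Invent. Math.} 85 (1986), 73--117.
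\bibitem{Rap} A. Rapinchuk, The congruence subgroup property for $S$-arithmetic subgroups of simple algebraic groups when $S$ has positive Dirichlet density, arXiv:2603.27472.
\bibitem{Ro} P. Rowley, Finite groups admitting a fixed-point-free automorphism group, \emph{J. Algebra} 174 (1995), 724--727.
\bibitem{Seg} Y. Segev, On finite homomorphic images of the multiplicative group of a division algebra, \emph{Ann. of Math.} 149 (1999), 219--251.
\bibitem{Se} J.-P. Serre, Le probl\`eme des groupes de congruence pour $\mathrm{SL}_2$, \emph{Ann. of Math.} 92 (1970), 489--527.
\bibitem{SSS} A. Shankar, A. Siad and A. Swaminathan, Counting integral points on symmetric varieties with applications to arithmetic statistics, arXiv:2304.01050.
\bibitem{Sta} H. Stark, Some effective cases of the Brauer--Siegel theorem, \emph{Invent. Math.} 23 (1974), 135--152.
\bibitem{Ste} R. Steinberg, Regular elements of semisimple algebraic groups, \emph{Publ. Math. IH\'ES} 25 (1965), 49--80.
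\bibitem{Th} J. Thorne, Vinberg's representations and arithmetic invariant theory, \emph{Algebra Number Theory} 7 (2013), 2331--2368.
\end{thebibliography}
\end{document}
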